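\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\g}{\mathfrak g}\newcommand{\h}{\mathfrak h}
\newcommand{\fk}{\mathfrak k}\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cK}{\mathcal K}\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\tX}{\widetilde X}
\newcommand{\Gr}{\mathrm{Gr}}\newcommand{\mc}{\mathrm{mc}}
\newcommand{\DR}{\mathrm{DR}}\newcommand{\Ind}{\mathrm{Ind}}
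\newcommand{\tr}{\mathrm{tr}}

\begin{document}
\title{Unitarity for Nonlinear Real Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this paper we give an algorithm which decides whether an irreducible
representation of a nonlinear real reductive group is unitary. Such groups
are hard to avoid, even for someone interested only in algebraic groups.
Duflo's description \cite{duflo} of the unitary dual of a real algebraic group
takes as input the unitary representations of two-fold covers of reductive
groups, and these covers need not be linear.

For linear groups there is an algorithm due to Adams, van Leeuwen, Trapa and
Vogan \cite{altv}. It deforms a standard module to a tempered one, and follows
the signature of a Hermitian form across the points of reducibility. Each
crossing requires three kinds of information. The first is the
Kazhdan--Lusztig--Vogan polynomials \cite{lv1}. The second is the orientation
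numbers, which turn these polynomials into signatures. The third, needed when
the Cartan involution $\theta$ is outer, is the twisted polynomials of
\cite{lv2} and \cite{av}. For nonlinear groups only the first has been
available, essentially for two-fold covers, through the work of Renard and
Trapa \cite{rt}. By \cite{vunit} a given module can be tested on finitely many
$K$-types, but this calls for the intertwining operators themselves and is not
a computation with characters.

More recently Davis and Vilonen \cite{dv2} proved a conjecture of Schmid and
Vilonen \cite{sv}: unitarity is determined by the action of $\theta$ on the
Hodge filtration. Their criterion holds for nonlinear groups, but it does not
compute the filtration. For linear groups the computation is supplied by
\cite{atv} and \cite{dv1}. It is observed in the introduction to \cite{dv2}
that the corresponding combinatorics is not explicitly understood for
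nonlinear groups.

Write $S$ for a maximal torus of the complexified maximal compact subgroup
$K$. We prove the following.

\begin{theorem}[cf.\ Theorem \ref{t:main}]\label{t:intro}
Let $G_\R$ be a connected semisimple Lie group with finite center. Let $V$ be
an irreducible Harish-Chandra module with real infinitesimal character and a
nonzero invariant Hermitian form. There is a finite algorithm which, starting
from the Beilinson--Bernstein parameter of $V$, produces two rational functions
$h(s,t)$ and $h(s\theta,t)$ on $S\times\C^\times$. Their expansions in $t^{-1}$
give the signature of the form on every $K$-type, and $V$ is unitary if and
only if
\[
h(s\theta,t)=\pm h(s,-t).
\]
\end{theorem}

By standard reductions (Section \ref{s:notation}) this settles the unitarity of
any irreducible representation of any real reductive group, linear or not. The
algorithm consists of division with remainder in character rings, followed by
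one recursion of Kazhdan--Lusztig type. Along the way it computes the ordinary
and twisted Kazhdan--Lusztig--Vogan polynomials for covers of every finite
degree.

Besides the criterion of \cite{dv2} there are two ingredients. The first,
Theorem \ref{t:window}, says that the Hodge filtration of a standard module,
viewed in equivariant $K$-theory, solves an interpolation problem. This takes
the place of the deformation to tempered modules. Since it applies equally to
the group generated by $K$ and $\theta$, it also takes the place of the tables
of signs for twisted parameters. Interpolation conditions of this kind come
from Okounkov's stable envelopes. They were established for motivic Chern
classes of orbits by Feh\'er, Rim\'anyi and Weber \cite{frw}, and with a twist,
for Bia{\l}ynicki-Birula cells, by Koncki and Weber \cite{kw}. We adapt their
localization argument to local systems and disconnected stabilizers.

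The Hodge filtration does not see weights, and the Kazhdan--Lusztig recursion
needs them. The second ingredient, Theorem \ref{t:tate}, closes this gap. It
says that the Hodge structures on the stalks of irreducible modules are of Tate
type up to a shift depending only on the parameters. For linear groups this is
known with an explicit shift \cite[Theorem 1.1]{dv1}, which is the source of the
orientation numbers. Our proof needs no formula for the shift, since the
algorithm finds it.

We make no claim about speed, and we do not obtain a closed description of the
unitary dual. We also do not treat representations of groups with infinite
center, except those which factor through a finite cover.

\section{Some notation and structure theory}\label{s:notation}

As in \cite{dv2}, a real reductive group is a finite cover of an open subgroup
of a real form of a connected complex reductive group. The unitarity question
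reduces to real infinitesimal character by passing to a Levi subgroup
\cite[Chapter 16]{knapp}. An irreducible module is unitary if and only if the
center of the real Lie algebra acts by imaginary scalars and one constituent of
the restriction to the connected derived group is unitary. (The constituents
are conjugate, and a positive form may be averaged over a maximal compact
subgroup.)

So we assume $G_\R$ is connected and semisimple with finite center. Let $G$ be
the simply connected complex group with Lie algebra $\g$. After replacing
$G_\R$ by a finite cover, $K$ is a connected finite cover of $G^\theta$. Put
\[
K^+=K\times\{1,\theta\}.
\]
The letter $L$ stands for either $K$ or $K^+$, and $R(\cdot)$ denotes a
representation ring. For a vector bundle or representation $E$ write
$\Lambda_uE=\sum_ku^k\Lambda^kE$.

Let $X$ be the flag variety and $n=\dim X$. Let $H$ be the abstract Cartan
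subgroup, $W$ the Weyl group, and $\tX\to X$ the usual $H$-torsor. The roots in
$\g/\fb$ are taken to be positive. The involution $\theta$ acts on $H$ and $W$
by a diagram automorphism $\theta_0$. The group $L$ has finitely many orbits on
$X$; for their structure see \cite{rs}.

For $x\in X$ choose a $\theta$-stable Cartan subalgebra $\h_x$ of $\fb_x$, and
identify it with the abstract one by means of $\fb_x$. Let $T_x$ be the
normalizer of $\h_x$ in the stabilizer $L_x$. Then $L_x$ is the semidirect
product of $T_x$ and a unipotent group, and $T_x^0$ is a torus. Let $N_x$ be the
normal space at $x$ to the orbit $Q$ of $x$. Fix a cocharacter $\xi_x$ of $K$
which is a positive multiple of $\rho^\vee+\theta\rho^\vee\in\h_x$.

\begin{lemma}\label{l:slice}
The cocharacter $\xi_x$ is central in $T_x$, and its weights on $N_x$ are
positive. There is a $T_x$-stable subvariety $\Sigma_x$ through $x$,
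equivariantly isomorphic to $N_x$, which is transverse to every orbit. Its
conormal bundle is equivariantly trivial with fiber $\Omega_{Q,x}$.
\end{lemma}

\begin{proof}
The group $T_x$ fixes $\rho^\vee$ and commutes with $\theta$, so it centralizes
$\xi_x$. Let $\fn$ be the sum of the positive root spaces of $\h_x$. Since
$\fk+\fb_x$ contains $\theta\fb_x$, we have
$N_x\simeq(\fn\cap\theta\fn)^{-\theta}$. If $\alpha$ and $\theta\alpha$ are
positive then $\langle\alpha,\rho^\vee+\theta\rho^\vee\rangle>0$. Take
$\Sigma_x=\exp(N_x)\cdot x$, a linear subspace of the cell $\exp(\fn)\cdot x$.
The map $K\times\Sigma_x\to X$ is submersive near $(1,x)$. It is therefore
submersive everywhere, because $\xi_x$ contracts $\Sigma_x$ to $x$.
\end{proof}

By the \emph{weights} of an element of $R(T_x)$ we always mean its weights
under $\xi_x$. Let $d_x$ be the weight of $\det N_x$, and set
\[
e_x=\Lambda_{-1}N_x^*\in R(T_x).
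\]
The weights of $e_x$ lie in $[-d_x,0]$. Its two extreme terms, $1$ and
$\pm\det N_x^*$, are units. Long division therefore gives the next statement.

\begin{lemma}\label{l:division}
Let $J\subset\R$ be a half-open interval of length $d_x$. Each element of
$R(T_x)$ is uniquely of the form $ae_x+b$, where $a,b\in R(T_x)$ and the weights
of $b$ lie in $J$.
\end{lemma}

\section{Parameters and Hodge Modules}\label{s:parameters}

We work with complex mixed Hodge modules, twisted as in \cite{dv1,dv2}. Fix a
real weight $\lambda$ of $H$, and assume $\theta_0\lambda=\lambda$ if $L=K^+$.
The twist is normalized so that global sections have infinitesimal character
$\lambda+\rho$. Put $\lambda_x=\langle\lambda,\xi_x\rangle$.

\begin{definition}
A \emph{parameter} with twist $\lambda$ is a pair $\gamma=(Q,\tau)$. Here
$Q=L\cdot x$ is an orbit, and $\tau$ is an irreducible representation of $T_x$
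on which $\mathrm{Lie}(T_x)$ acts by $\lambda$. Put $l(\gamma)=\dim Q$. The pair
$\gamma^*=(Q,\tau^*)$ is a parameter with twist $-\lambda$.
\end{definition}

There are finitely many parameters with a given twist. Each defines a unitary
twisted local system on $Q$, also written $\gamma$, to which we give Hodge type
$(0,0)$. For $j:Q\to X$ let
\[
\Delta_\gamma=j_!\gamma,\qquad \nabla_\gamma=j_*\gamma,\qquad
C_\gamma=j_{!*}\gamma .
\]
These are shifted so that their stalks on $Q$ lie in degree $0$. Thus each is a
Hodge module shifted by $-l(\gamma)$, and $C_\gamma$ is pure of weight $0$. We
call $\gamma$ \emph{clean} if $\Delta_\gamma\to\nabla_\gamma$ is an isomorphism.

Let $A=\Z[t_1^{\pm1},t_2^{\pm1}]$, where $t_1^at_2^b$ is the class of a line of
type $(a,b)$, and put $q=t_1t_2$. The Grothendieck group $\cM(\lambda)$ of
$L$-equivariant $\lambda$-twisted mixed Hodge modules is free over $A$. Each of
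the three families above is a basis. Define elements of $A$ by
\begin{equation}\label{e:PR}
C_\gamma=\sum_\delta P_{\delta\gamma}\Delta_\delta,\qquad
\nabla_\gamma=\sum_\delta R_{\delta\gamma}\Delta_\delta .
\end{equation}
The coefficient of $\Delta_\delta$ in a complex is the alternating sum of the
multiplicity spaces of $\delta$ in its stalks. Complex conjugation interchanges
$t_1$ and $t_2$, and takes $\Delta_\gamma,\nabla_\gamma$ to
$\Delta_{\gamma^*},\nabla_{\gamma^*}$. Hence
\begin{equation}\label{e:conj}
R_{\delta\gamma}(1,t)=R_{\delta^*\gamma^*}(t,1).
\end{equation}

The next two results are proved as in \cite{lv1} and \cite{ms}.

\begin{lemma}\label{l:pure}
The stalk $H^i(C_\gamma)_x$ is pure of weight $i$.
\end{lemma}

\begin{proof}
The torsor $\tX$ is trivialized over $\Sigma_x$ by $\exp(N_x)$. By
transversality $C_\gamma|_{\Sigma_x}$ is pure of weight $0$, and it is locally
constant along the orbits of $\xi_x$. By contraction
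$H^i(C_\gamma)_x=H^i(\Sigma_x,C_\gamma)$. The left side has weights at most $i$,
and the right side has weights at least $i$.
\end{proof}

Let $\iota$ denote Verdier duality composed with conjugation. It preserves
$\cM(\lambda)$, and
\begin{equation}\label{e:iota}
\iota(t_1^at_2^b)=t_1^{-b}t_2^{-a},\qquad
\iota\Delta_\gamma=q^{-l(\gamma)}\nabla_\gamma,\qquad
\iota C_\gamma=q^{-l(\gamma)}C_\gamma .
\end{equation}

\begin{proposition}\label{p:recursion}
We have $P_{\gamma\gamma}=1$, and $P_{\delta\gamma}=0$ for all other $\delta$
with $l(\delta)\ge l(\gamma)$. If $l(\delta)<l(\gamma)$, then $P_{\delta\gamma}$
is the sum of the terms of total degree less than $l(\gamma)-l(\delta)$ in
\begin{equation}\label{e:recursion}
\sum_{l(\eta)>l(\delta)}q^{l(\gamma)-l(\eta)}R_{\delta\eta}\,\iota(P_{\eta\gamma}).
\end{equation}
\end{proposition}

\begin{proof}
The first assertion is clear. Put $d=l(\gamma)-l(\delta)$. By \eqref{e:PR} and
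\eqref{e:iota}, the sum \eqref{e:recursion} equals
$P_{\delta\gamma}-q^d\iota(P_{\delta\gamma})$. By Lemma \ref{l:pure} and the
support condition on $C_\gamma$, all terms of $P_{\delta\gamma}$ have total
degree less than $d$. Those of $q^d\iota(P_{\delta\gamma})$ then have total
degree greater than $d$.
\end{proof}

Now let $V$ be as in Theorem \ref{t:intro}, with infinitesimal character
$\lambda+\rho$ dominant. Then $V=\Gamma(X,M)$ for a unique irreducible
$K$-equivariant twisted $D$-module $M$. Since $V$ is Hermitian it is isomorphic
to its twist by $\theta$. So $\theta_0\lambda=\lambda$, and $M$ extends to
$K^+$. Thus $M=C_\gamma[l(\gamma)]$ for a parameter $\gamma$ of $K^+$, which we
call a \emph{parameter of $V$}. Put $F_pV=\Gamma(X,F_pM)$.

\begin{theorem}[{\cite[Theorems 1.3, 1.8, 1.9]{dv2}}]\label{t:dv}
In this setting:
\begin{enumerate}
\item[(a)] $H^i(X,F_pM)=0$ for all $p$ and all $i>0$.
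\item[(b)] $V$ is unitary if and only if $\pm\theta$ acts on $\Gr^F_pV$ by
$(-1)^p$ for all $p$.
\item[(c)] Up to one overall sign, the signature of the invariant form on a
$K$-isotypic subspace of $V$ equals the signature of the involution
$(-1)^p\theta$ on the same isotypic subspace of $\bigoplus_p\Gr^F_pV$.
\end{enumerate}
\end{theorem}

Theorem 1.9 of \cite{dv2} is stated for the form invariant under the compact
real form, together with the action of $\theta$. Part (c) follows because the
two forms differ by $\theta$.

\section{Interpolation}\label{s:window}

Let $\cK$ be the Grothendieck group of $L$-equivariant coherent sheaves on $X$,
and let $r_x:\cK\to R(T_x)$ be the derived restriction to $x$. For a twisted
mixed Hodge module $M$ the complexes $\Gr^F_p\DR(M)$ are $\cO_X$-linear. Put
\[
\mc(M)=\sum_p[\Gr^F_p\DR(M)]\,t^{-p}\in\cK[t^{\pm1}].
\]
This extends to $\cM(\lambda)$, with $t_1$ acting by $t$ and $t_2$ by $1$. From
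the definition of the de Rham complex,
\begin{equation}\label{e:gr}
\mc(M)=(-1)^n\,\Lambda_{-t}\Omega_X\cdot\sum_p[\Gr^F_pM]\,t^{-p}.
\end{equation}

Let $\gamma=(Q,\tau)$. Choose an equivariant resolution $\pi:Y\to\overline Q$
which is an isomorphism over $Q$, such that $D=Y\setminus Q$ has simple normal
crossings. Let $\gamma^{>0}$ and $\gamma^{\ge0}$ be the Deligne extensions of
$\gamma$ to $Y$ whose residues have eigenvalues in $(0,1]$ and $[0,1)$. Then
\begin{equation}\label{e:log}
\begin{aligned}
\mc(\Delta_\gamma)&=\pi_*\bigl(\Lambda_{-t}\Omega_Y(\log D)\otimes\gamma^{>0}\bigr),\\
\mc(\nabla_\gamma)&=\pi_*\bigl(\Lambda_{-t}\Omega_Y(\log D)\otimes\gamma^{\ge0}\bigr).
\end{aligned}
\end{equation}
This follows from the logarithmic comparison theorem \cite[3.11]{saito2} and the
compatibility of $\Gr^F\DR$ with proper direct images \cite[2.3.7]{saito1}. The
twist plays no role here, since the residues and the graded complexes do not
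depend on a local trivialization of $\tX$. In particular both classes are
polynomials in $t$ of degree at most $n$.

\begin{definition}
Let $x$ lie in the orbit $Q'$. The \emph{local character} of $E\in\cK[t]$ at $x$
is
\[
\ell_x(E)=r_x(E)\big/\Lambda_{-t}\Omega_{Q',x}\in R(T_x)[[t]].
\]
\end{definition}

\begin{theorem}\label{t:window}
Let $\gamma=(Q,\tau)$ be a parameter with twist $\lambda$.
\begin{enumerate}
\item[(a)] At the base point $x$ of $Q$, both $\mc(\Delta_\gamma)$ and
$\mc(\nabla_\gamma)$ have local character $\tau e_x$.
\item[(b)] If $x\notin Q$, the weights of $\ell_x(\mc\,\Delta_\gamma)$ lie in
$[\lambda_x-d_x,\lambda_x)$, and those of $\ell_x(\mc\,\nabla_\gamma)$ lie in
$(\lambda_x-d_x,\lambda_x]$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part (a) follows from \eqref{e:log} and the self-intersection formula. In (b) we
may assume $x\in\overline Q$. Write $\xi,\Sigma$ for $\xi_x,\Sigma_x$. Let
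$\overline\gamma$ be either Deligne extension, and $\ell$ the corresponding
local character.

Since $\Sigma$ is transverse to all orbits, it is transverse to $\pi$ and to
the restrictions of $\pi$ to the strata of $D$. So $Y'=\pi^{-1}(\Sigma)$ is
smooth and $D'=D\cap Y'$ has simple normal crossings. Moreover
$\Omega_Y(\log D)|_{Y'}$ is an extension of $\Omega_{Y'}(\log D')$ by the trivial
bundle with fiber $\Omega_{Q',x}$, where $Q'$ is the orbit of $x$. By base
change, $\ell$ is the restriction to $x$ of the direct image on $\Sigma$ of
\[
\cE=\Lambda_{-t}\Omega_{Y'}(\log D')\otimes\overline\gamma .
\]
The fixed locus $\Phi$ of $\xi$ in $Y'$ lies over $x$, so it is projective. The
localization theorem \cite{thomason}, applied to the central torus
$\xi(\C^\times)$ of $T_x$, gives
\begin{equation}\label{e:localization}
\ell/e_x=\chi\bigl(\Phi,\ \cE|_\Phi\big/\Lambda_{-1}N^*_{\Phi/Y'}\bigr).
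\end{equation}
This holds if both sides are expanded as series with weights bounded above. It
also holds if both are expanded with weights bounded below.

Fix $y\in\Phi$. Let $D_1,\dots,D_k$ be the components of $D'$ through $y$, and
$w_j$ the weight of the normal line to $D_j$ at $y$. We claim that some $w_j$ is
positive. Consider the Bia{\l}ynicki-Birula submanifold through $y$ whose
tangent space is the sum of the weight spaces of weight $\le0$. Its points have
limits under $\xi(z)$ as $z\to\infty$, and the only point of $\Sigma$ with this
property is $x$. So the submanifold lies in $\pi^{-1}(x)\subset D'$, and near
$y$ it lies in one $D_j$. For this $j$ we have $w_j>0$.

The Lie algebra of $K$ acts on $\overline\gamma$ by the logarithmic connection
plus the twist. Hence the weights of $\overline\gamma_y$ have the form
\[
\lambda_x-\sum_ja_jw_j,
\]
where $a_j$ is an eigenvalue of the residue along $D_j$. (For example
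$\cO(-D_j)$ has residue $1$ and weight $-w_j$.) The weights of
$\Omega_{Y'}(\log D')_y$ are those of $\Omega_{Y',y}$, except that each $-w_j$ is
replaced by $0$. So in the quotient on the right of \eqref{e:localization}, the
extreme weights coming from the other directions cancel. In the expansion
bounded above, the component of $y$ contributes weights at most the largest
value of
\[
\lambda_x-\sum_{w_j>0}a_jw_j-\sum_{w_j<0}(1-a_j)|w_j| .
\]
In the expansion bounded below it contributes weights at least the smallest
value of
\[
\lambda_x+\sum_{w_j>0}(1-a_j)w_j+\sum_{w_j<0}a_j|w_j| .
\]
All $a_j$ lie in $[0,1]$, so the first bound is $\le\lambda_x$ and the second is
$\ge\lambda_x$. By the claim, the first inequality is strict for $\gamma^{>0}$
and the second is strict for $\gamma^{\ge0}$. Multiplying by $e_x$, whose
weights lie in $[-d_x,0]$, gives (b).
\end{proof}

\begin{corollary}\label{c:R}
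Let $x\in X$. The part of weight $\lambda_x$ in $\ell_x(\mc\,\nabla_\gamma)$ is
\[
\sum_{\delta=(L\cdot x,\tau')}R_{\delta\gamma}(t,1)\,\tau' .
\]
\end{corollary}

\begin{proof}
Apply $\ell_x\circ\mc$ to \eqref{e:PR}. By Theorem \ref{t:window}, the part of
weight $\lambda_x$ in $\ell_x(\mc\,\Delta_\delta)$ is $\tau'$ if
$\delta=(L\cdot x,\tau')$, and is zero if $\delta$ is on another orbit.
\end{proof}

\section{Solving the Interpolation Problem}\label{s:solve}

In this section we show that Theorem \ref{t:window} determines the two classes
and leads to a way of computing them. List the orbits as $Q_1,\dots,Q_m$ in
order of decreasing dimension, with base points $x_i$. We write $r_i,\ell_i,e_i$
for $r_{x_i},\ell_{x_i},e_{x_i}$.

\begin{lemma}\label{l:triangular}
\begin{enumerate}
\item[(a)] If $E\in\cK$ and $r_j(E)=0$ for all $j<i$, then $r_i(E)$ is divisible
by $e_i$. If all $r_j(E)$ vanish then $E=0$.
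\item[(b)] For each $\tau\in R(T_{x_i})$ there is a class $E_i(\tau)\in\cK$ with
$r_j(E_i(\tau))=0$ for $j<i$ and $r_i(E_i(\tau))=\tau e_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The set $Z_i=\bigcup_{j\ge i}Q_j$ is closed, and there is an exact sequence of
Grothendieck groups of equivariant coherent sheaves
\[
G^L(Z_{i+1})\to G^L(Z_i)\to R(T_{x_i})\to0.
\]
If $E$ comes from a class on $Z_i$ with image $\tau$, then $r_j(E)=0$ for $j<i$
and $r_i(E)=\tau e_i$. This gives (b). Since $e_i$ is not a zero divisor, (a)
follows by induction on $i$.
\end{proof}

We need to be able to write these classes down. We describe the case $L=K^+$;
for $L=K$ omit $\theta$. Put $S^+=S\times\{1,\theta\}$. The set $X^S$ has $|W|$
elements.

For $E\in\cK$, a semisimple element $g\in K^+$ and $y\in X^g$, let $E(g,y)$ be
the trace of $g$ on the derived fiber of $E$ at $y$. This is invariant under
conjugation and locally constant in $y$. We may conjugate $g$ into $S^+$, and
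then each component of $X^g$ contains a point of $X^S$. By Lemma
\ref{l:triangular}(a), $E$ is therefore determined by the finite list of Laurent
polynomials
\begin{equation}\label{e:list}
s\mapsto E(s,y)\quad(y\in X^S),\qquad
s\mapsto E(s\theta,y)\quad(y\in X^{S^+}).
\end{equation}
The characters $r_i(E)$ are obtained from this list by substitution. One
substitution suffices for each connected component of $T_{x_i}$.

Let $Q_0=K/B_K$ be the closed orbit of a $\theta$-stable Borel subalgebra, and
$u:Q_0\to X$ the inclusion. The equivariant line bundles $\cL$ on $Q_0$
correspond to the characters of $S^+$. For a set $\kappa$ of simple reflections
let $\pi_\kappa$ be the projection from $X$ to the corresponding partial flag
variety, and put $\partial_\kappa=\pi_\kappa^*\pi_{\kappa*}$. On the lists
\eqref{e:list}, for generic $g$, we have
\begin{align*}
(u_*\cL)(g,y)&=\cL(g,y)\det(1-g\,|\,N_y^*)\quad\text{for $y\in Q_0$, and $0$ otherwise},\\
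(\partial_\kappa E)(g,y)&=\sum_{y'\in F^g}E(g,y')\big/\det(1-g\,|\,\Omega_{F,y'}),
\end{align*}
where $F$ is the fiber of $\pi_\kappa$ through $y$. The class $\Ind_K^{K^+}E$ has
entries $E(s,y)+E(s,\theta y)$ on $S$, and vanishes on $S\theta$.

\begin{lemma}\label{l:span}
The group $\cK$ is spanned by the classes
\[
\partial_{\kappa_k}\cdots\partial_{\kappa_1}u_*\cL
\qquad\text{and}\qquad
\Ind_K^{K^+}\partial_{s_k}\cdots\partial_{s_1}u_*\cL\qquad(k\le n),
\]
where the $\kappa_j$ are $\theta_0$-orbits of simple reflections and the $s_j$
are simple reflections.
\end{lemma}

\begin{proof}
Direct image along $Q_0\times X\to X$ is surjective on equivariant $K$-theory,
because $\chi(\cO_{Q_0})=1$. Relative position partitions $Q_0\times X$ into
bundles $Y_w$ of Schubert cells over $Q_0$, and $\theta Y_w=Y_{\theta_0w}$.

Suppose $\theta_0w=w$. The $K$-group of $Y_w$ is spanned by pullbacks of the
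$\cL$. Write $w$ as a reduced product of the longest elements of orbits
$\kappa_1,\dots,\kappa_k$. The corresponding Bott--Samelson variety over $Q_0$
maps equivariantly onto $\overline Y_w$, isomorphically over $Y_w$. The direct
image of $\cL$ from it to $X$ is a class of the first kind. If $\theta_0w\ne w$,
the $K^+$-equivariant sheaves on $Y_w\cup Y_{\theta_0w}$ are induced from $K$,
and the same argument gives classes of the second kind. Conclude by induction
on the length of $w$.
\end{proof}

To find $E_i(\tau)$, take finitely many of the classes in Lemma \ref{l:span}.
The conditions of Lemma \ref{l:triangular}(b) on an integer combination of them
form a finite system of linear equations. The system has a solution once enough
classes are included. This need only be done for finitely many $\tau$, since
$R(T_{x_i})$ is a finitely generated $R(L)$-module. So the $E_i(\tau)$ and the
substitutions above form a finite table which depends only on the group. We
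extend $E_i$ linearly to polynomials in $t$.

\begin{proposition}\label{p:solve}
Let $\gamma=(Q_k,\tau)$. Put $\tau_k=\tau$, and $\tau_i=0$ for $i\ne k$. Work
modulo $t^{n+1}$, and start with $E=0$. For $i=1,\dots,m$ in turn, use Lemma
\ref{l:division} to write
\[
\ell_i(E)=ae_i+b,\qquad\text{with the weights of $b$ in }
[\lambda_{x_i}-d_{x_i},\lambda_{x_i}),
\]
and replace $E$ by $E+E_i\bigl((\tau_i-a)\Lambda_{-t}\Omega_{Q_i,x_i}\bigr)$. The
final value of $E$ is $\mc(\Delta_\gamma)$. The same procedure with the intervals
$(\lambda_{x_i}-d_{x_i},\lambda_{x_i}]$ produces $\mc(\nabla_\gamma)$.
\end{proposition}

\begin{proof}
After step $i$ the weights of $\ell_i(E)-\tau_ie_i$ lie in the $i$th interval,
and later steps do not change $\ell_i(E)$. Let $E'$ be the difference between
the final $E$ and the asserted class. By Theorem \ref{t:window}, each
$\ell_i(E')$ has its weights in the $i$th interval. Suppose $i$ is the first
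index with $r_i(E')\ne0$. Then $\ell_i(E')$ is divisible by $e_i$ by Lemma
\ref{l:triangular}(a), so it vanishes by Lemma \ref{l:division}. This is a
contradiction, so $E'=0$. Nothing is lost modulo $t^{n+1}$, by \eqref{e:log}.
\end{proof}

\section{Hodge Types}\label{s:tate}

So far we can compute $R_{\delta\gamma}(t,1)$, whereas Proposition
\ref{p:recursion} needs both variables. From now on \emph{degree} refers to the
grading of $A$ with $\deg t_1=1$ and $\deg t_2=-1$.

\begin{theorem}\label{t:tate}
There is a $\Q$-valued function $\sigma$ on the parameters with twist $\lambda$
such that $P_{\delta\gamma}$ and $R_{\delta\gamma}$ are homogeneous of degree
$\sigma(\gamma)-\sigma(\delta)$, for all $\gamma$ and $\delta$.
\end{theorem}

The proof occupies this section, and $L=K$ until its last paragraph. We let the
whole Weyl group act on a family of twists, and reach every parameter from
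minimal ones. This way of organizing parameters comes from \cite{ic4} and, for
nonlinear groups, from \cite{rt} and \cite[Sections 7--8]{at}.

Let $A_+\subset A$ consist of the Laurent polynomials in $-t_1,-t_2$ with
nonnegative coefficients. By Lemma \ref{l:pure} we have
$P_{\delta\gamma}\in A_+$. By \emph{setting $q=1$} we mean the substitution
$t_1=z$, $t_2=z^{-1}$. It takes a monomial of $A_+$ of degree $k$ to $(-z)^k$.
So it causes no cancellation in $A_+$.

\subsection{Intertwining operators}

Regard twisted complexes as complexes on $\tX$. Then $\cM(\lambda)$ depends only
on $\lambda$ modulo the weight lattice. Let $\cM$ be the direct sum of the
$\cM(\mu)$ over the classes $\mu$ of the elements of $W\lambda$.

Let $s=s_\alpha$ be a simple reflection. An \emph{$s$-line} is a fiber of
$\pi_s$. Let $Z_s\subset\tX\times\tX$ be the $G$-orbit attached to the Tits
representative of $s$; both projections are $\mathbb A^1$-bundles. Put
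$I_s=\mathrm{pr}_{1!}\mathrm{pr}_2^*$. This maps $\cM(\mu)$ to $\cM(s\mu)$. The
following facts are standard (see \cite{lv1,ms}).
\begin{enumerate}
\item[(1)] The $I_s$ satisfy the braid relations.
\item[(2)] If $\langle\mu,\alpha^\vee\rangle\in\Z$, then $I_s+1=\pi_s^*\pi_{s*}$
and $(I_s+1)(I_s-q)=0$ on $\cM(\mu)$.
\item[(3)] Otherwise the kernel defining $I_s$ is clean, so that
$I_s=\mathrm{pr}_{1*}\mathrm{pr}_2^*$, and $I_s^2=q$ on $\cM(\mu)$.
\end{enumerate}
We call (2) and (3) the \emph{integral} and \emph{nonintegral} cases. Let $B_s$
be the functor $\pi_s^*\pi_{s*}$ in the integral case, and $I_s$ in the
nonintegral case. It commutes with $!$- and $*$-extension from any locally
closed union of $s$-lines, and preserves purity of weight $0$. By the
decomposition theorem,
\begin{equation}\label{e:positive}
B_sC_\gamma\in\sum_\delta A_+C_\delta .
\end{equation}
In the nonintegral case $B_s^2=q$ then forces $B_sC_\gamma$ to be a monomial
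times a single $C_\delta$.

The orbits cut an $s$-line $F$ in one of three ways: $F$ lies in one orbit; or
$F$ is a point and a copy of $\mathbb A^1$; or $F$ is two points and a copy of
$\C^\times$. Define the \emph{split rank} of the orbit of $x$, and of the
parameters on it, to be $\dim\h_x^{-\theta}$. It is constant on $F$ in the first
two cases. In the third it is larger by one on $\C^\times$ than at the two
points. The orbit of $x$ meets $F$ in $\C^\times$ exactly when $\alpha$ is real
for $x$, and in $\mathbb A^1$ exactly when $\alpha$ is complex and
$\theta\alpha<0$.

Suppose $\gamma$ is a parameter on $Q$ and $Q\cap F=\C^\times$. Then
$\gamma|_{\C^\times}$ is a sum of twisted local systems of rank one. Each has a
pair of exponents in $\R/\Z$ at the two ends, with sum
$\pm\langle\mu,\alpha^\vee\rangle$. Since $\gamma$ is irreducible, the unordered
pair is the same for all summands. We call it the pair of \emph{exponents} of
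$\gamma$ at $s$.

\subsection{The cross action}

\begin{lemma}\label{l:cross}
Set $q=1$. Modulo parameters of split rank larger than that of $\gamma$,
\[
I_s\Delta_\gamma=\pm z^k\Delta_{s\times\gamma}
\]
for some $k\in\Z$ and some parameter $s\times\gamma$ of the same split rank as
$\gamma$.
\end{lemma}

\begin{proof}
Let $F$ be the $s$-line through $y$. The stalk of $I_s\Delta_\gamma$ at $y$ is
the compactly supported cohomology of $\Delta_\gamma$ on $F\setminus\{y\}$, over
which $Z_s$ trivializes the torsor.

Suppose first that $y$ is not in a piece $\C^\times$. Let $y'$ be the other point
of $F$ fixed by $\h_y$. Then $F\setminus\{y,y'\}$ lies in one orbit, and $T_y$
acts on it by rotations. The contribution of this set is divisible by $q-1$. So
at $q=1$ the stalk at $y$ is the stalk of $\Delta_\gamma$ at $y'$, up to a
character of $T_y$. The points $y$ and $y'$ have the same split rank. This proves
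the lemma unless the orbit $Q$ of $\gamma$ meets $s$-lines in $\C^\times$, since
any remaining stalks have larger split rank. In that case it shows that only the
stalks on $Q$ survive.

So let $y\in Q\cap F=\C^\times$. In the integral case with nonzero exponents,
$\pi_{s!}\Delta_\gamma=0$, and $I_s\Delta_\gamma=-\Delta_\gamma$. In the integral
case with zero exponents, $\gamma=\pi_s^*\gamma_1$ on $Q$, and
$\pi_{s!}\gamma=(q-\epsilon)\gamma_1$. Here $\epsilon$ is the sign character of
the action on the two ends. So at $q=1$ we get $-\epsilon\gamma$.

In the nonintegral case there is nontrivial monodromy about $y$. Each summand of
rank one therefore contributes a single line, in degree $1$, to the cohomology
of $\C^\times\setminus\{y\}$. There is an involution of $F$ which fixes $y$ and
interchanges the ends. So the Hodge type of this line depends only on the
unordered pair of exponents, and is the same for all summands.

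In every case we have found $\pm z^k$ times a sum of parameters whose ranks, as
local systems, add up to the rank of $\gamma$. Since $I_s^2=1$ at $q=1$, the sum
has only one term.
\end{proof}

Thus at $q=1$ the $I_s$ define an action of $W$ on $\cM$ which preserves the
filtration by split rank. On the associated graded module it has the form
$w\Delta_\gamma=\pm z^{k(w,\gamma)}\Delta_{w\times\gamma}$, with
$k(vw,\gamma)=k(v,w\times\gamma)+k(w,\gamma)$. Put
\begin{equation}\label{e:sigma0}
\sigma_0(\gamma)=\frac1{|W|}\sum_{w\in W}k(w,\gamma).
\end{equation}
Then $\sigma_0(\gamma)=k(w,\gamma)+\sigma_0(w\times\gamma)$. In other words, if
$\Delta_\gamma$ is given degree $\sigma_0(\gamma)$, then at $q=1$ all $I_s$ and
$B_s$ preserve degrees on the associated graded module.

\subsection{Clean parameters}

A \emph{word} is a product of operators $B_s$.

\begin{lemma}\label{l:generate}
Every $C_\gamma$ occurs in $BC_\eta$ for some word $B$ and some clean parameter
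$\eta$.
\end{lemma}

\begin{proof}
Let $Q$ be the orbit of $\gamma$. By \eqref{e:positive} and induction, it is
enough to show that either $\gamma$ is clean, or $C_\gamma$ occurs in some
$BC_\delta$ with $l(\delta)<l(\gamma)$. Call $s$ a \emph{descent} of $\gamma$ if
$Q$ meets $s$-lines in $\mathbb A^1$, or meets them in $\C^\times$ and one
exponent is zero.

Suppose $s$ is a descent. In the integral case $\gamma=\pi_s^*\gamma_1$ on $Q$.
Let $\delta$ be a summand of $\pi_s^*\gamma_1$ on a smaller orbit in
$\pi_s^{-1}\pi_s(Q)$. Then $\gamma_1$ is a summand of $\pi_{s*}\delta$. So
$B_sC_\delta$ is supported on $\overline Q$ and contains $C_\gamma$.

In the nonintegral case consider the restriction of $C_\gamma$ to an $s$-line
meeting $Q$. It is a sum of twisted local systems of rank one, each defined on
the complement of a point and extended by zero. A nontrivial local system of
rank one on $\C^\times$ has no cohomology, so $B_sC_\gamma$ vanishes on $Q$.
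Hence $B_sC_\gamma$ is a monomial times $C_\delta$ with $l(\delta)<l(\gamma)$,
and $C_\gamma$ occurs in $B_sC_\delta$.

Now let $J$ be the set of $s$ for which $Q$ meets $s$-lines in $\C^\times$.
Suppose $s\in J$ is not a descent of $\gamma$. Then $\gamma$ extends cleanly over
$\pi_s^{-1}\pi_s(Q)$. In the integral case $B_s$ kills $\Delta_\gamma$ and
$\nabla_\gamma$. In the nonintegral case the stalks of $B_s\Delta_\gamma$ at the
two ends vanish. So there is a parameter $\gamma'$ on $Q$ such that, up to a
shift and a Hodge line, $B_s$ takes $\Delta_\gamma,C_\gamma,\nabla_\gamma$ to
$\Delta_{\gamma'},C_{\gamma'},\nabla_{\gamma'}$. Also $C_\gamma$ occurs in
$B_sC_{\gamma'}$. Let $\mathcal P$ be the set of parameters reached from $\gamma$
by repeating this move. If one of them has a descent, we are done.

Suppose none has a descent. Then for $x\in Q$ each simple root $\alpha$ outside
$J$ has $\theta\alpha>0$. So the parabolic subalgebra of type $J$ containing
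$\fb_x$ is $\theta$-stable, and all roots of its Levi factor are real. Hence
$\overline Q$ is the inverse image of a closed orbit under $\pi_J$. Every other
orbit in $\overline Q$ meets $s$-lines in finite sets for some $s\in J$.
Otherwise its closure would be a union of fibers of $\pi_J$, and would equal
$\overline Q$.

For $\delta\in\mathcal P$ let $M_\delta$ be the cone of
$\Delta_\delta\to\nabla_\delta$. For $s\in J$, the complex $B_sM_\delta$ is
either zero or another $M_{\delta'}$, up to a shift and a Hodge line. Assume some
$M_\delta$ is nonzero. Choose $\delta$, and an orbit $Q'$ in the support of
$M_\delta$, with $\dim Q'$ as large as possible. Choose $s\in J$ and an $s$-line
$F$ which meets $Q'$ in a nonempty finite set. The orbit which is dense in $F$
has dimension $\dim Q'+1$, so $M_\delta|_F$ has finite support. The stalk of
$B_sM_\delta$ at a general point of $F$ is then the direct sum of the stalks of
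$M_\delta|_F$, and is nonzero. This contradicts the choice of $Q'$. So $\gamma$
is clean.
\end{proof}

\subsection{An inner product}

For $M,N\in\cM$ let $(M,N)\in A$ be the class of
$R\Gamma_c(\tX,M\otimes\overline N)$. This is linear in $M$, and semilinear in
$N$ for the involution $t_1\leftrightarrow t_2$. Distinct summands $\cM(\mu)$ are
orthogonal, as one sees by integrating over the fibers of $\tX\to X$. Let
$c\in\Z[q]$ be the class of $R\Gamma_c(K\times H)$.

\begin{lemma}\label{l:pairing}
The operators $B_s$ are self-adjoint, and the $\Delta_\gamma$ are orthogonal. If
$\gamma$ is a parameter on the orbit of $x$, then
\[
(\Delta_\gamma,\Delta_\gamma)=c\,q^{-u}(q-1)^{-r},\qquad
r=\dim T_x,\quad u=\dim K_x-r .
\]
\end{lemma}

\begin{proof}
By the projection formula $(I_sM,N)$ is the class of
$R\Gamma_c(Z_s,\mathrm{pr}_2^*M\otimes\mathrm{pr}_1^*\overline N)$. Interchanging
the two factors changes $Z_s$ only by a translation in $H$, which acts trivially
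on $\cM$. So $I_s$ is self-adjoint, and hence so is $B_s$.

Parameters on different orbits are orthogonal. Let $\gamma=(Q,\tau)$ and
$\delta=(Q,\tau')$ have the same twist. Then $\gamma\otimes\overline\delta$ is
the untwisted local system on $Q$ attached to the representation
$\tau\otimes\tau'^*$ of $T_x/T_x^0$. Its cohomology consists of the invariants in
$H_c^*(K/K_x^0)\otimes\tau\otimes\tau'^*$. The group $T_x$ acts on $\g$ by inner
automorphisms, so it centralizes $\h_x$. Thus it lies in the connected group
$Z_K(T_x^0)$, and acts trivially on $H_c^*(K/T_x^0)$. It then acts trivially on
$H_c^*(K/K_x^0)$ as well. The result follows from Schur's lemma, since $K_x^0$ is
connected and solvable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:tate}]
Let $\eta,\eta'$ be clean and let $B$ be a word. Let $f$ be the coefficient of
$\Delta_\eta$ in $B\Delta_{\eta'}$. Since $\Delta_{\eta'}=C_{\eta'}$, we have
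$f\in A_+$. Suppose $f\ne0$. Then $f$ is nonzero at $q=1$, so by Lemma
\ref{l:cross} the split rank of $\eta$ is at least that of $\eta'$. By Lemma
\ref{l:pairing} the coefficient of $\Delta_{\eta'}$ in $B^{op}\Delta_\eta$ is also
nonzero, where $B^{op}$ is the reversed word. So the two split ranks are equal.

At $q=1$, then, $f$ is a matrix entry of $B$ on the associated graded module. By
\eqref{e:sigma0} it is homogeneous of degree $\sigma_0(\eta')-\sigma_0(\eta)$.
There is no cancellation, so the same is true of $f$ itself. By Lemma
\ref{l:pairing} it follows that, for all words $B$ and $B'$,
\begin{equation}\label{e:homogeneous}
(B'\Delta_{\eta'},B\Delta_\eta)\ \text{ is homogeneous of degree }
\sigma_0(\eta')-\sigma_0(\eta).
\end{equation}

For each $\gamma$ use Lemma \ref{l:generate} to choose a clean $\eta_\gamma$ and
an element $D_\gamma=B\Delta_{\eta_\gamma}$ containing $C_\gamma$. Choose a
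monomial $m_\gamma\in A_+$ occurring in the coefficient of $C_\gamma$, and put
\[
\sigma(\gamma)=\sigma_0(\eta_\gamma)-\deg m_\gamma .
\]
Compute $(D_\gamma,D_\delta)/c$ in the orthogonal basis, and expand each
$(q-1)^{-r}$ in powers of $q^{-1}$. The result is a sum of monomials of $A_+$ with
nonnegative coefficients. Among its terms are those of
$m_\gamma P_{\delta\gamma}\overline m_\delta$, multiplied by a power of $q$. By
\eqref{e:homogeneous} all these terms have degree
$\sigma_0(\eta_\gamma)-\sigma_0(\eta_\delta)$. Since
$\deg\overline m_\delta=-\deg m_\delta$, the polynomial $P_{\delta\gamma}$ is
homogeneous of degree $\sigma(\gamma)-\sigma(\delta)$.

Now allow $L=K^+$. Averaging $\sigma$ and $\sigma\circ\theta$, we may assume
$\sigma$ is $\theta$-invariant on the parameters of $K$ with twist $\lambda$. A
parameter of $K^+$ restricts to one parameter of $K$, or to two interchanged by
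$\theta$. Give it the corresponding value of $\sigma$. The multiplicity spaces in
the stalks for $K^+$ are subspaces of sums of those for $K$. By Lemma
\ref{l:pure} there is no cancellation among the latter, so the assertion about
$P_{\delta\gamma}$ holds for $K^+$. Finally, for either group, give
$\Delta_\gamma$ degree $\sigma(\gamma)$. Then $C_\gamma$ has degree
$\sigma(\gamma)$. By \eqref{e:iota}, $\iota$ preserves degrees, so
$\nabla_\gamma$ also has degree $\sigma(\gamma)$. This is the assertion about
$R_{\delta\gamma}$.
\end{proof}

\begin{corollary}\label{c:two}
Put $f(t)=R_{\delta^*\gamma^*}(t,1)$. If $f=0$ then $R_{\delta\gamma}=0$.
Otherwise there is a unique integer $k$ with $R_{\delta\gamma}(t,1)=t^kf(t)$, and
\[
R_{\delta\gamma}=t_1^kf(q).
\]
\end{corollary}

\begin{proof}
A homogeneous element of $A$ has the form $t_1^kf(q)$. Setting $t_1=1$ and using
\eqref{e:conj} identifies $f$. Setting $t_2=1$ identifies $k$.
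\end{proof}

\section{The Algorithm}\label{s:algorithm}

We now put the pieces together, with $L=K^+$.

\begin{theorem}\label{t:main}
Let $V$ be as in Theorem \ref{t:intro}, and let $\gamma$ be a parameter of $V$,
with twist $\lambda$. Carry out the following steps.
\begin{enumerate}
\item[(1)] For all parameters $\delta$ with twist $\pm\lambda$, compute
$\mc(\Delta_\delta)$ and $\mc(\nabla_\delta)$ by Proposition \ref{p:solve}.
\item[(2)] Compute the $R_{\eta\delta}$ by Corollaries \ref{c:R} and \ref{c:two}.
\item[(3)] Compute the $P_{\delta\gamma}$ by Proposition \ref{p:recursion}.
\item[(4)] Put $E=\sum_\delta P_{\delta\gamma}(t,1)\,\mc(\Delta_\delta)$. For
generic $g$ in $S$ or in $S\theta$, put
\begin{equation}\label{e:h}
h(g,t)=(-1)^{n-l(\gamma)}\sum_{y\in X^g}
\frac{E(g,y)}{\det(1-g\,|\,\Omega_{X,y})\,\det(1-tg\,|\,\Omega_{X,y})}.
\end{equation}
\end{enumerate}
Then the expansion of the rational function $h$ in $t^{-1}$ is
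\begin{equation}\label{e:expansion}
h(g,t)=\sum_p\tr(g\,|\,\Gr^F_pV)\,t^{-p}.
\end{equation}
Let $a_\mu(t)$ and $b_\mu(t)$ be the coefficients of the character of a $K$-type
$\mu$ in the expansions of $h(s,t)$ and $h(s\theta,t)$. Up to one overall sign,
the invariant form has signature
\[
\Bigl(\tfrac12\bigl(a_\mu(1)+b_\mu(-1)\bigr),\
\tfrac12\bigl(a_\mu(1)-b_\mu(-1)\bigr)\Bigr)
\]
on the multiplicity space of $\mu$. Moreover $V$ is unitary if and only if
$h(s\theta,t)=\pm h(s,-t)$.
\end{theorem}

\begin{proof}
Each step is finite. By \eqref{e:PR} we have $E=\mc(C_\gamma)$. Let
$M=C_\gamma[l(\gamma)]$. By \eqref{e:gr},
\[
\sum_p[\Gr^F_pM]\,t^{-p}=(-1)^{n-l(\gamma)}E\big/\Lambda_{-t}\Omega_X,
\]
expanded in $t^{-1}$. By Theorem \ref{t:dv}(a), $\Gr^F_pV=\chi(X,\Gr^F_pM)$. For
generic $g$ the set $X^g$ is finite, and the Lefschetz formula gives
\eqref{e:expansion}. Since $V$ is admissible, $a_\mu$ and $b_\mu$ are Laurent
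polynomials. The formula for the signature is then Theorem \ref{t:dv}(c).
Finally, $\theta$ acts on $\Gr^F_pV$ by a sign $\epsilon$ if and only if
$\tr(s\theta)=\epsilon\,\tr(s)$ there for all $s\in S$. So the last assertion is
Theorem \ref{t:dv}(b).
\end{proof}

\begin{remark}
The test for unitarity is a single identity of rational functions, so no bound
on $K$-types is needed. To find the signature on a particular $\mu$, one expands
until the coefficients of $a_\mu$ add up to the multiplicity of $\mu$ in $V$. That
multiplicity is given by the $P_{\delta\gamma}(1,1)$ and the $K$-multiplicities of
standard modules. Steps (1)--(3) also apply with $L=K$, for any real twist, and
compute the characters of all irreducible modules with real infinitesimal
character.
\end{remark}

Fix $\gamma=(Q,\tau)$. The $\theta_0$-fixed twists for which $\gamma$ is a
parameter form a rational affine space $\mathcal A$. Divide it into facets by the
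hyperplanes $\lambda_{x_i}\in\Z$, $1\le i\le m$.

\begin{corollary}\label{c:facets}
The function $h$ is constant on each facet of $\mathcal A$. In particular, all the
nonzero modules given by the points of one facet with $\lambda+\rho$ dominant have
the same signature.
\end{corollary}

\begin{proof}
For two twists in the same facet, corresponding intervals in Proposition
\ref{p:solve} contain the same integers. The same is true for the negatives of
these twists. So if $\delta$ is a parameter for both, step (1) gives the same
classes for $\delta$ and for $\delta^*$. By Corollaries \ref{c:R} and
\ref{c:two}, every $\eta$ with $R_{\eta\delta}\ne0$ is again a parameter for
both, with the same $R_{\eta\delta}$. Steps (3) and (4) involve only parameters
reached from $\gamma$ in this way.
\end{proof}

The continuous parameters of unitary representations are bounded (see
\cite[Chapter IV]{bw}). So, as for linear groups, the unitary representations with
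real infinitesimal character and a given $(Q,\tau)$ are found by finitely many runs
of the algorithm, each at a rational twist.

\section{Examples}

\subsection{Example: Covers of $SL(2,\R)$}

Here $K=S$ is a torus. Write its characters as $z^k$, with $k$ rational and with
roots $z^{\pm2}$. Put $\nu=\lambda+1\ge0$. There are two closed orbits $x_\pm$. A
parameter $\gamma$ of $K$ on the open orbit is a coset $k_0+2\Z$ of weights, and we
take $|k_0|\le1$. By Theorem \ref{t:window}, $\mc(\Delta_\gamma)$ restricts to
$(1-t)z^{\pm k_\pm}$ at $x_\pm$, where
\[
k_\pm\in[\lambda-2,\lambda),\qquad k_\pm\equiv\pm k_0\pmod2 .
\]
Suppose $\lambda\not\equiv\pm k_0\pmod 2$. Then $\gamma$ is clean, and \eqref{e:h}
gives
\[
h(s,t)=\sum_{k\in k_0+2\Z}z^kt^{-p(k)},\qquad
p(k)=\min\{p\ge0 : |k|<\nu+1+2p\}.
\]
The involution $\theta$ acts on consecutive weights by opposite signs. So $V$ is
unitary exactly when only one weight has $p(k)=0$, that is, when $\nu<1-|k_0|$.
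This is the complementary series of \cite{pukanszky}.

\subsection{Example: The double cover of $SL(3,\R)$}

In this case $\theta$ is outer and $K=SL(2,\C)$. Write
$s=\mathrm{diag}(z,z^{-1})$. There are four $K$-orbits: the closed orbit $Q_0$, two
orbits of dimension two interchanged by $\theta$, and the open orbit. The stabilizer
in $K$ of a point of the open orbit is the quaternion group. Let $U$ be the
two-dimensional representation of $K$, with $\theta$ acting trivially. Let $\gamma$
be the parameter on the open orbit obtained by restricting $U$, with
$\lambda+\rho=\rho/2$. We compute on $S\theta$, where the classes attached to the
two middle orbits vanish.

At one of the two $S$-fixed points $y\in Q_0$, the element $s\theta$ acts on
$\Omega_{Q_0,y}$ by $z^{-2}$, and on $N_y^*$ by $-z^{-2}$ and $-z^{-4}$. We have
$\lambda_y=-2$ and $d_y=6$. Since $\lambda_y$ is even, $Q_0$ carries no genuine
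parameter. So $\mc(C_\gamma)$ and $\mc(\Delta_\gamma)$ agree on $S\theta$.

In the first step of Proposition \ref{p:solve} we may take
$E=U\otimes\Lambda_{-t}\Omega_X$. Its local character at $y$ is
\[
(z+z^{-1})(1+tz^{-2})(1+tz^{-4}).
\]
Divide by $e_y=(1+z^{-2})(1+z^{-4})$. The remainder with weights in $[-8,-2)$ is
\[
(t-1)z^{-3}(1+z^{-2})(1+tz^{-2}).
\]
The second fixed point is obtained by replacing $z$ with $z^{-1}$. Adding the two
terms of \eqref{e:h} gives
\[
h(s\theta,t)=\sum_{p\ge0}(-t)^{-p}\,\frac{z^{4p+2}-z^{-4p-2}}{z-z^{-1}} .
\]
The module $V$ is the one studied by Torasso \cite{torasso}, whose $K$-types have
dimensions $2,6,10,\dots$, each occurring once. The formula says that the $K$-type
of dimension $4p+2$ lies in $\Gr^F_pV$, and that $\theta$ acts on it by $(-1)^p$.
This recovers the unitarity of $V$.

\end{document}
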